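\documentclass[12pt, letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Th}{\operatorname{Th}}
\newcommand{\Cs}{\mathcal{C}}
\newcommand{\dc}{d_{\mathcal{C}}}
\newcommand{\ol}{\overline}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\theoremstyle{plain}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\title{Small cancellation groups and Dehn fillings inside hyperbolic Coxeter groups that virtually fiber}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper shows that every finitely presented $C'(1/8)$ small cancellation group, and hence a random group of low density, virtually embeds as a quasiconvex subgroup of a \emph{hyperbolic} right-angled Coxeter group that virtually fibers over $\Z$. We also prove that the class of groups with such an embedding is closed under deep Dehn filling. This is a form of Wise's Malnormal Special Quotient Theorem in which the ambient Coxeter group remains hyperbolic. The main tool is a thickening of cube complexes whose vertices may be arbitrary convex subcomplexes.
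\end{abstract}

\section{Introduction}

A group \emph{virtually fibers} if some finite index subgroup maps onto $\Z$ with finitely generated kernel. Hyperbolic right-angled Coxeter groups of every virtual cohomological dimension were constructed by Januszkiewicz and \'Swi\k{a}tkowski \cite{JS} and by Osajda \cite{Osajda}. Using the criterion of Jankiewicz, Norin, and Wise \cite{JNW}, Lafont, Minemyer, Sorcar, Stover, and Wells found examples in each dimension at least two that virtually fiber \cite{LMSSW}. Italiano, Migliorini, and Ng then made the kernels finitely presented in each dimension at least three \cite{IMN}.

These groups are built for the purpose, and one would like to know how much of the world of hyperbolic groups they contain. By theorems of Agol \cite{Agol} and Haglund--Wise \cite{HW}, every cubulated hyperbolic group virtually embeds in a right-angled Coxeter group. That Coxeter group is in general not hyperbolic, which is a real obstacle in applications such as \cite{DFWZ}. The embeddings into hyperbolic right-angled Coxeter groups that we know of in the literature start from a group that already comes with a negatively curved right-angled structure, as for surface groups \cite{Scott} and certain arithmetic lattices \cite{ALR}.

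Call a group \emph{hyperbolically special} if it has a finite index subgroup isomorphic to a quasiconvex subgroup of a hyperbolic right-angled Coxeter group. We show that this property is generic, and that it survives one of the main operations used to build hyperbolic groups.

\begin{mainthm}\leavevmode
\begin{enumerate}
\item Every finitely presented $C'(1/8)$ group is hyperbolically special.
\item Let $G$ be hyperbolically special, and let $P_1,\dots,P_n$ be an almost malnormal collection of infinite quasiconvex subgroups. There are finite index subgroups $P_i'\le P_i$ such that $G/\ncl{N_1,\dots,N_n}$ is hyperbolically special whenever each $N_i$ is a finite index normal subgroup of $P_i$ contained in $P_i'$.
\end{enumerate}
In both cases the ambient hyperbolic right-angled Coxeter group can be chosen to virtually fiber with finitely presented kernel.
\end{mainthm}

Without hyperbolicity of the Coxeter group, part (1) follows from Wise's cubulation \cite{Wise04} and Agol's theorem, and part (2) is Wise's Malnormal Special Quotient Theorem \cite{Wise21}. Hyperbolicity is the new point. The final sentence then follows quickly from \cite{LMSSW,IMN}.

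A right-angled Coxeter group is hyperbolic exactly when its defining graph is \emph{square-free}, meaning that it has no induced $4$-cycle. The graph used by Haglund and Wise records which hyperplanes of a cubulation cross, and it acquires squares in two ways. Some are present in the universal cover, and others are created on passing to a compact quotient.

To remove the first kind we let certain disjoint hyperplanes commute. The difficulty is that new edges tend to create new squares. We control this by extending the thickening of \cite{Osajda,LMSSW} from vertices to convex subcomplexes. To remove the second kind we use Dehn filling. The proof goes as follows.

\begin{enumerate}
\item In a CAT(0) cube complex with square-free links, join two convex subcomplexes when they meet a common cube. We show that the resulting graph is square-free.
\item The groups in the Main Theorem are quotients of groups that virtually act on such complexes. We represent each hyperplane of a cubulation of the quotient by convex sets upstairs, and obtain a square-free graph $\Delta$ containing the crossing graph.
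\item By a sequence of further Dehn fillings, we find a finite quotient $\Gamma$ of $\Delta$ that is still square-free.
\item Labeling hyperplanes by vertices of $\Gamma$ embeds a finite index subgroup in the Coxeter group of $\Gamma$. Finally we enlarge $\Gamma$ so that its Coxeter group virtually fibers.
\end{enumerate}

\begin{rmk}
Part (1) applies with overwhelming probability to random groups of density less than $1/16$ \cite{Ollivier}, and to one-relator groups $\langle S\mid w^m\rangle$ with $m\ge 8$. By Rips's construction \cite{Rips}, every finitely presented group is therefore a quotient of a hyperbolically special group by a finitely generated normal subgroup. Part (2) can be iterated, starting from these groups or from the high dimensional groups of \cite{JS,Osajda,LMSSW}. Taking convex cores \cite{Haglund} shows that all the resulting groups are virtually fundamental groups of compact cube complexes with flag, square-free links.
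\end{rmk}

\begin{rmk}
The natural goal is to decide whether every cubulated hyperbolic group is hyperbolically special, and we have not achieved this. Steps 3 and 4 work in that generality, but Step 2 does not. In particular our methods do not cover all $C'(1/6)$ groups or all closed hyperbolic $3$-manifold groups.
\end{rmk}

\section{Fibering, Thickenings, and Fillings}

We write $W_\Gamma$ for the right-angled Coxeter group of a finite graph or flag complex $\Gamma$, and refer to \cite{Davis} for its properties. ``Virtually special'' always means virtually compact special. Hyperbolically special groups are hyperbolic and virtually special \cite{Haglund,HW}, hence residually finite.

\subsection{Coxeter groups that virtually fiber}

For a simplex $\sigma$ of a flag complex $M$, possibly empty, let $M\setminus\sigma$ be the full subcomplex on the remaining vertices. We use two results of \cite{IMN}. The first extends an argument of \cite{LMSSW}.

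\begin{thm}[{\cite[\S3 and \S4]{IMN}}]\label{thm:IMN}
Let $M$ be a finite square-free flag complex.
\begin{enumerate}
\item Suppose that $M$ is not a cone and that every $M\setminus\sigma$ is simply connected. Let $\widehat M$ be the graph on the ordered pairs $(v,w)$ of distinct nonadjacent vertices of $M$, in which two pairs are adjacent when their first entries are equal or adjacent. Then $W_{\widehat M}$ virtually fibers with finitely presented kernel.
\item Suppose that $M$ has homological dimension at least two and that every $M\setminus\sigma$ is connected. Then $M$ is a full subcomplex of a finite square-free flag complex $N$ for which every $N\setminus\sigma$ is simply connected.
\end{enumerate}
\end{thm}

\begin{lem}\label{lem:overgroup}
Every hyperbolic right-angled Coxeter group $W_\Gamma$ is a quasiconvex subgroup of one that virtually fibers with finitely presented kernel.
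\end{lem}

\begin{proof}
First add a disjoint icosahedron to $\Gamma$. Take a cycle $C$ with $2|V(\Gamma)|$ marked vertices spaced three apart. Join each vertex of $\Gamma$ to two marked vertices by new paths of length three, using each marked vertex once. No new edge lies on a cycle of length at most four. So the resulting flag complex $M$ is square-free, and $H_2(M)\ne0$.

Delete a simplex from $M$. What remains of $C$ is connected. Each surviving vertex of $\Gamma$ keeps one of its two paths, and each surviving interior vertex of a path is joined along that path to a surviving endpoint. Thus every $M\setminus\sigma$ is connected.

Let $N\supset M$ be given by Theorem \ref{thm:IMN}(2). The cone points of $N$ span a simplex disjoint from $M$, and after deleting them Theorem \ref{thm:IMN}(1) applies. The graph $\widehat N$ comes from $N$ by replacing vertices with nonempty cliques. Hence it is square-free and contains $\Gamma$ as an induced subgraph.
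\end{proof}

\subsection{Convex thickenings of cube complexes}

Distances in a CAT(0) cube complex are measured in the $1$-skeleton, and $N(H)$ denotes the carrier of a hyperplane $H$. The complex is \emph{$5$-large} if all its vertex links are square-free. The Davis complex of a hyperbolic right-angled Coxeter group is an example.

\begin{defn}
Two convex subcomplexes of a CAT(0) cube complex $X$ \emph{touch} if some cube meets both. Let $\alpha$ be a map from a set $V$ to the nonempty convex subcomplexes of $X$. The \emph{convex thickening} $\Th_\alpha(X)$ is the graph on $V$ in which distinct $u,v$ are adjacent when $\alpha(u)$ and $\alpha(v)$ touch.
\end{defn}

When $\alpha$ takes its values in the vertices, this is the $1$-skeleton of the $\alpha$-thickening of \cite{LMSSW}, and the next theorem is due to Osajda \cite{Osajda}. It is also an analogue of the fact that intersection graphs of subtrees are chordal \cite{Gavril}. The first paragraph of the proof is a familiar argument about grids of hyperplanes; compare \cite{Hagen,Genevois}.

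\begin{thm}\label{thm:thick}
Every convex thickening of a $5$-large CAT(0) cube complex is square-free.
\end{thm}

\begin{proof}
A \emph{grid} consists of disjoint hyperplanes $H,H'$ and disjoint hyperplanes $J,J'$ such that both of $H,H'$ cross both of $J,J'$. We claim that there are no grids. A hyperplane separating $H$ from $H'$ crosses $J$ and $J'$, so it can replace $H'$. Hence if there is a grid, there is one with $N(H)\cap N(H')\neq\emptyset$ and $N(J)\cap N(J')\ne\emptyset$. By the Helly property the four carriers share a vertex. The four dual edges at this vertex form an induced $4$-cycle in its link, which is impossible.

Next, convex subcomplexes $A,B$ touch if and only if the hyperplanes separating them pairwise cross. Indeed, a cube meeting both is crossed by all these hyperplanes. Conversely, they are exactly the hyperplanes separating a closest pair of vertices $a\in A$, $b\in B$. If they pairwise cross, then $a$ and $b$ are opposite corners of a cube.

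Suppose now that each of $A,A'$ touches each of $B,B'$, while $A,A'$ do not touch and $B,B'$ do not touch. There are disjoint halfspaces $h\supset A$ and $h'\supset A'$ bounded by disjoint hyperplanes, and likewise $j\supset B$ and $j'\supset B'$.

We claim that $h\cap j\neq\emptyset$. If not, then $h$ and $j$ must be complementary, since $A$ touches $B$. But then $j'\subsetneq h$ and $h'\subsetneq j$. The hyperplanes bounding $j'$ and $h'$ are thus disjoint and separate $B'$ from $A'$, a contradiction. By symmetry each of $h,h'$ meets each of $j,j'$. Since $h\cap h'=j\cap j'=\emptyset$, the four bounding hyperplanes form a grid, and this is again a contradiction.
\end{proof}

\subsection{Dehn fillings}\label{sec:fillings}

We use slim triangles to define $\delta$-hyperbolicity, with $\delta$ a positive integer. The following standard facts will be used repeatedly.

\begin{lem}\label{lem:thin}
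Let $Q,Q_1,\dots,Q_4$ be $\lambda$-quasiconvex subsets of a $\delta$-hyperbolic graph.
\begin{enumerate}
\item If $x,y$ are within $C$ of $Q$, then a geodesic $[x,y]$ lies within $C+\lambda+2\delta$ of $Q$. Its points at distance more than $C+2\delta$ from both ends lie within $\lambda+2\delta$ of $Q$.
\item Suppose that $Q_i$ and $Q_{i+1}$ are within $C$ of a common point for each $i$ modulo $4$. After a cyclic relabeling, there is a vertex $p$ within $C_1$ of $Q_1,Q_2,Q_3$ and a vertex $q$ within $C_1$ of $Q_1,Q_4,Q_3$. Here $C_1$ depends only on $C,\lambda,\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) holds because quadrilaterals are $2\delta$-slim. For (2), approximate the quadrilateral on the four given points by a tree, take its branch points, and apply (1).
\end{proof}

Let $G$ be hyperbolic and let $P_1,\dots,P_n$ be an almost malnormal collection of infinite quasiconvex subgroups. Then $G$ is hyperbolic relative to the $P_i$ \cite{Bowditch}. Let $d$ be the word metric of a finite generating set containing generating sets of the $P_i$.

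The \emph{cusped space} $\Cs$ of Groves and Manning \cite{GM} is obtained from the Cayley graph by attaching a \emph{horoball} to each coset $gP_i$. Its vertices are the pairs $(x,m)\in gP_i\times\mathbb N$, where $m$ is the \emph{depth} and $(x,0)=x$. Edges join $(x,m)$ to $(x,m+1)$, and join $(x,m)$ to $(y,m)$ when $x,y$ are within $2^m$ in the word metric of $P_i$. The graph $\Cs$ is locally finite and hyperbolic. We write $\dc$ for its metric, and $p_0$ for the vertex of depth zero on the vertical ray through $p$.

In this paper a \emph{filling} is a quotient $\ol G=G/K$, where $K=\ncl{N_1,\dots,N_n}$ and $N_i$ is a finite index normal subgroup of $P_i$. A statement holds for \emph{long} fillings if it holds whenever the $N_i$ avoid a suitable finite subset of $G\setminus\{1\}$. Bars denote images modulo $K$, and we keep the symbols $d$ and $\dc$ for the quotient metrics. For the horoball $Y$ on $gP_i$, put $N_Y=gN_ig^{-1}$. We need the following facts.

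\begin{itemize}
\item[(F1)] For long fillings, $K\cap P_i=N_i$, the group $\ol G$ is hyperbolic, and $K$ avoids any prescribed finite subset of $G\setminus\{1\}$ \cite{GM,Osin}. There are $\delta$ and $\mu$ such that, for all long fillings, $\Cs/K$ is $\delta$-hyperbolic and its horoballs are $\mu$-quasiconvex. See \cite[Prop.\ 2.3]{AGM09}, \cite[App.\ A]{Agol}, and \cite[Lem.\ 3.26]{GM}.

\item[(F2)] Fix $R$. For long fillings, if $1\ne k\in K$ and $\dc(x,kx)\le R$, then $x$ has depth greater than $R$ in a horoball $Y$, and $k\in N_Y$. This follows from (F1). If the depth is at most $R$, then $k$ is conjugate into a fixed finite set, and otherwise $k$ preserves $Y$.

\item[(F3)] On both $G$ and $\ol G$ we have $\dc\le d\le f(\dc)$, where $f(t)=t2^t$. For each fixed filling, $\ol G\to\Cs/K$ is a quasi-isometric embedding, because the groups $P_i/N_i$ are finite.

\item[(F4)] There is a constant $c$ with the following property. For $x,y\in G$, every vertex of depth zero on a geodesic of $\Cs$ from $x$ to $y$ is within word distance $c$ of every word geodesic from $x$ to $y$. See \cite[\S8]{Hruska} and \cite{Sisto}.

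\item[(F5)] If $G$ is virtually special, there are finite index subgroups of the $P_i$ such that $\ol G$ is hyperbolic and virtually special whenever the $N_i$ lie in them. This is the Malnormal Special Quotient Theorem \cite{Wise21,AGM16}.
\end{itemize}

\section{Thickenings that produce square-free cubulations}

\begin{defn}
A \emph{square-free cubulation} of a group $G$ is a geometric action on a CAT(0) cube complex $Z$, together with a $G$-invariant square-free graph $\Delta$ whose vertices are the hyperplanes of $Z$. We require that crossing hyperplanes be adjacent in $\Delta$, and that $\Delta$ have finitely many orbits of edges.
\end{defn}

The last condition says that adjacent hyperplanes are a bounded distance apart. The complex $Z$ itself need not be $5$-large. This section constructs square-free cubulations for both families in the Main Theorem.

\subsection{Small cancellation groups}

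\begin{prop}\label{prop:sc}
Every finitely presented $C'(1/8)$ group has a square-free cubulation.
\end{prop}

Write $G=F/K$, where $F$ is free and $K$ is the normal closure of the relators. Let $T$ be the Cayley tree of $F$ with each edge subdivided in two, and measure all lengths in $T$. A \emph{line} $Y$ is the axis of a conjugate $n_Y$ of a relator, and $|Y|$ is the translation length of $n_Y$. The small cancellation condition says that a line $Y$ overlaps any other line in length less than $|Y|/8$.

Call two edges of a line $Y$ \emph{opposite on $Y$} if the distance between their midpoints is a nonzero multiple of $|Y|/2$. This generates an equivalence relation on the edges of $T$. The $K$-orbits of classes are Wise's walls in the Cayley complex of $G$. By \cite{Wise04}, $G$ acts geometrically on the dual cube complex $Z$, whose hyperplanes correspond to these walls.

For a class $E$, let $A_E$ be the union of its edges and of all lines containing one of them. This is a subtree of $T$. If $Y$ contains an edge of $E$, then $n_YE=E$.

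\begin{lem}\label{lem:overlap}
If a line $Y$ contains no edge of $E$, then $Y\cap A_E$ has length less than $|Y|/4$.
\end{lem}

\begin{proof}
This is clear if $E$ is a single edge lying on no line. Otherwise let $x,y\in Y\cap A_E$. There are lines $Y_1,\dots,Y_m$ with $m\geq2$, $x\in Y_1$ and $y\in Y_m$, and edges $e_i\subset Y_i\cap Y_{i+1}$ of $E$, such that $e_{i-1},e_i$ are opposite on $Y_i$ for $1<i<m$. Take $m$ minimal.

Suppose $m\ge3$. By minimality, consecutive lines are distinct. For $1<i<m$, the segments $Y_{i-1}\cap Y_i$ and $Y_i\cap Y_{i+1}$ have length less than $|Y_i|/8$. They are therefore separated in $Y_i$ by a segment $b_i$ of length more than $|Y_i|/4$. By descending induction on $i$, each edge of $b_i$ separates $Y_{i-1}$ from $Y_{i+1}\cup\dots\cup Y_m$. Hence $b_2\subset[x,y]\subset Y$. This forces $Y=Y_2$, which contains an edge of $E$, a contradiction.

So $m=2$. Then $[x,y]$ is covered by $Y\cap Y_1$ and $Y\cap Y_2$, each of length less than $|Y|/8$.
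\end{proof}

We use Greendlinger's Lemma in the following form \cite[Thm.\ V.4.5]{LS}. Let $w$ be a nontrivial reduced cyclic word representing a conjugacy class in $K$. Then $w$ is a relator or its inverse, or $w$ has two disjoint subwords that are each more than $5/6$ of a relator, or it has three disjoint subwords that are each more than half of a relator. The idea of closing up a lifted polygon by successive rotations appears in \cite{DHS}.

\begin{proof}[Proof of Proposition \ref{prop:sc}]
Join two distinct walls in $\Delta$ if they have representatives $E,E'$ with $A_E\cap A_{E'}\neq\emptyset$. Crossing walls pass through a common relator, so they are adjacent. A vertex of $T$ lies on finitely many lines, and the edges of a line fall into finitely many classes. Hence $\Delta$ has finitely many orbits of edges.

A $4$-cycle in $\Delta$ lifts to a sequence of classes $E_0,\dots,E_4=kE_0$, with $k\in K$, whose subtrees $A_i=A_{E_i}$ meet consecutively. Among all such lifts, starting at any vertex of the cycle, choose one minimizing the translation length $|k|$. If $k=1$, we have four subtrees meeting cyclically. Two opposite ones then meet \cite{Gavril}, and the cycle has a diagonal.

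Suppose $k\ne1$, and extend the sequence by $E_{i+4}=kE_i$. The union of the $A_i$ is connected and $k$-invariant, so it contains the axis $\ell$ of $k$. We can therefore cut the circle $\ell/\langle k\rangle$ at no more than four points, so that every lift to $\ell$ of each resulting arc lies in some $A_i$.

Apply Greendlinger's Lemma to the label of this circle. If the label is a relator, one of the arcs is at least a quarter of it. If there are two subwords longer than $5/6$ of a relator, one of them has at most two cut points in its interior. If there are three subwords longer than half a relator, one of them has at most one. In every case we obtain a line $Y$, a segment $s\subset\ell\cap Y$, and an index $i$ with
\[
|Y|/2<|s|\le\min\{|k|,|Y|\}\qquad\text{and}\qquad|s\cap A_i|\ge|Y|/4 .
\]
By Lemma \ref{lem:overlap}, $n_YE_i=E_i$. Write $s=[x,x']$, oriented in the direction of $k$, and let $n=n_Y^{\pm1}$ translate in the opposite direction along $s$. Then
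\[
d(x,nkx)\le d(x,nx')+d(x',kx)=(|Y|-|s|)+(|k|-|s|)<|k|.
\]
The lift $E_i,nE_{i+1},\dots,nE_{i+4}=nkE_i$ now contradicts minimality.
\end{proof}

\subsection{Long fillings}

\begin{prop}\label{prop:fill}
Let $G$ and $P_1,\dots,P_n$ be as in part (2) of the Main Theorem. There are finite index subgroups $P_i'\le P_i$ such that every filling with $N_i\le P_i'$ is hyperbolic and has a finite index subgroup with a square-free cubulation.
\end{prop}

Here we have no description of the hyperplanes of $\ol G$, and their quasiconvexity constants depend on the filling. We will enlarge them in $\Cs/K$ so that the constants become uniform, and then apply Theorem \ref{thm:thick} inside balls that lift to $G$.

Fix a finite index normal subgroup $G_0\le G$ that is quasiconvex in a hyperbolic right-angled Coxeter group with Davis complex $X$. Let $\varphi\colon G\to X^{(0)}$ be a $G_0$-equivariant quasi-isometric embedding. We only consider fillings with $N_i\le G_0$, so that $K\le G_0$. Increase $\delta$ so that $X$ and the Cayley graph of $G$ are also $\delta$-hyperbolic, and set
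\[
\lambda=\mu+4\delta,\qquad c_0=f(2\lambda+4\delta).
\]

\begin{defn}
A set $S$ of vertices of $\Cs/K$ is \emph{full} if it is $\lambda$-quasiconvex and contains every horoball in which it has a vertex of positive depth. For $z\in G$ and $M\ge0$, put
\[
S[z,M]=\{g\in G: d(z,g)\le M,\ \ol g\in S\}.
\]
\end{defn}

If $S$ is full, then
\begin{equation}\label{eq:shallow}
\dc(p,S)\le\lambda+2\delta\quad\Longrightarrow\quad d(p_0,S\cap\ol G)\le c_0 .
\end{equation}
Indeed, if $p$ has depth more than $\lambda+2\delta$, then $S$ contains its horoball, and so $p_0\in S$. Otherwise $\dc(p_0,S)\le2\lambda+4\delta$, and by fullness a nearest point of $S$ to $p_0$ has depth zero.

\begin{lem}\label{lem:localqc}
There is $\kappa$ with the following property. For every $M$ and all long fillings, the sets $S[z,M]$ with $S$ full are $\kappa$-quasiconvex in $G$.
\end{lem}

\begin{proof}
In this proof all bounds are independent of $M$ and of the filling. Let $\widetilde S\subset G$ be the preimage of $S\cap\ol G$. Take $t,t'\in S[z,M]$, a word geodesic $\gamma$ between them, and a geodesic $\sigma$ of $\Cs$ between them. By (F2) with $R=4M$, the image of $\sigma$ is a geodesic, so it lies within $\lambda$ of $S$.

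Let $u,u'$ be consecutive vertices of depth zero on $\sigma$. Both are within $c_0$ of $\widetilde S$ by \eqref{eq:shallow}. If $\sigma$ goes deeper than $\lambda$ between them, then $u,u'$ lie in a peripheral coset contained in $\widetilde S$. If it does not, then $d(u,u')$ is bounded, because distance through a horoball grows only logarithmically. In both cases a word geodesic $[u,u']$ stays boundedly close to $\widetilde S$.

By (F4), the concatenation of these word geodesics stays boundedly close to $\gamma$. It joins the endpoints of $\gamma$, so $\gamma$ also stays boundedly close to it. Thus $\gamma$ lies within a bounded distance $\kappa_0$ of $\widetilde S$.

Finally, let $p\in\gamma$ be more than $\kappa_0+2\delta$ from both endpoints. Slimness of the triangle $z,t,t'$ gives $d(z,p)\le M-\kappa_0$. So a nearest point of $\widetilde S$ to $p$ lies in $S[z,M]$, and we may take $\kappa=\kappa_0+2\delta$.
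\end{proof}

Choose $\kappa'$ so that $\varphi$ takes $\kappa$-quasiconvex sets to $\kappa'$-quasiconvex sets. Choose an integer $r>\kappa'+2\delta$ such that points at distance at most $2c_0$ in $G$ have images at distance at most $r$. For $U\subset G$, let $U^+\subset X$ be the convex hull of the $r$-neighborhood of $\varphi(U)$. The next lemma says that touching of these hulls can be seen at a bounded scale.

\begin{lem}\label{lem:locality}
There is $M_0\geq c_0$ with the following property. If $U,U'\subset G$ are $\kappa$-quasiconvex and $U^+$ touches $U'^+$, then $(U\cap B)^+$ touches $(U'\cap B)^+$ for some ball $B\subset G$ of radius $M_0$.
\end{lem}

\begin{proof}
The convex hull of a quasiconvex subset of $X$ lies in a neighborhood of it whose radius depends only on $X$ and the quasiconvexity constant \cite{Haglund}. So there are $z\in U$ and $z'\in U'$ with $d(\varphi z,\varphi z')\le b$, where the integer $b$ does not depend on $U,U'$. Put $b'=b+r+4\delta+2$. Choose $M_0$, independent of $z$, so that the ball $B$ of radius $M_0$ about $z$ contains every $g$ with $d(\varphi z,\varphi g)\le b'+\kappa'$.

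Let $J$ be a hyperplane separating $(U\cap B)^+$ from $(U'\cap B)^+$. By the description of touching in the proof of Theorem \ref{thm:thick}, it suffices to show that $J$ separates $U^+$ from $U'^+$. Since $J$ separates $\varphi z$ from $\varphi z'$, its carrier passes within $b$ of both. Enlarging $M_0$, we may assume that $B$ has the same property with respect to $z'$ as it has with respect to $z$. By symmetry, then, we need only show that $J$ does not cross $U^+$.

Suppose it does. Then for some $t\in U$, either $J$ crosses a geodesic $[\varphi z,\varphi t]$, or $\varphi t$ is at distance less than $r$ from $N(J)$. In the first case let $y$ be a vertex of this geodesic in $N(J)$. In the second let $y=\varphi t$.

If $d(\varphi z,y)\le b'$, then $\varphi(U\cap B)$ has a point at distance less than $r$ from $N(J)$. If $d(\varphi z,y)>b'$, consider the point of $[\varphi z,y]$ at distance $b+2\delta+1$ from $\varphi z$. It is more than $r+2\delta$ from $y$. Since $N(J)$ is convex and quadrilaterals are $2\delta$-slim, it lies within $2\delta$ of $N(J)$. It also lies within $\kappa'$ of $\varphi(U\cap B)$, so the same conclusion holds. Either way $J$ crosses $(U\cap B)^+$, a contradiction.
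\end{proof}

Call full sets $S,S'$ \emph{linked} if, for some $z\in G$, the sets $S[z,M_0]^+$ and $S'[z,M_0]^+$ are nonempty and touch. We call $z$ a \emph{witness}. This relation is invariant under $G_0/K$, and every $K$-translate of a witness is a witness. By \eqref{eq:shallow}, two full sets are linked whenever they pass within $\lambda+2\delta$ of a common vertex.

\begin{lem}\label{lem:linked}
The following holds for long fillings. If $S_1,\dots,S_4$ are full and $S_i$ is linked to $S_{i+1}$ for each $i$ modulo $4$, then $S_1$ is linked to $S_3$ or $S_2$ is linked to $S_4$.
\end{lem}

\begin{proof}
Let $z_i$ be a witness for $S_i,S_{i+1}$, so that both sets are within $M_0$ of $\ol z_i$. Take $p$, $q$, and an integer $C_1\geq M_0$ from Lemma \ref{lem:thin}(2). If $\dc(p,q)\ge2(C_1+2\delta+1)$, then $S_1$ and $S_3$ pass within $\lambda+2\delta$ of a vertex of $[p,q]$, and they are linked.

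Otherwise all four sets are within $C_2=3C_1+4\delta+2$ of $p$. If $p$ has depth more than $C_2$, they all contain its horoball and we are done. So we may assume that all four are within $2C_2$ of $\ol z$, for some $z\in G$. Put
\[
L=2C_2+2\delta+1,\qquad M=f(2L)+M_0,\qquad U_i=S_i[z,M].
\]
The number $M$ does not depend on the filling. By Lemma \ref{lem:localqc}, the $U_i$ are therefore $\kappa$-quasiconvex for long fillings.

We claim that $U_i^+$ touches $U_{i+1}^+$. If $\dc(\ol z,\ol z_i)<2L$, translate $z_i$ by $K$ so that $d(z,z_i)\le f(2L)$. Then $U_i$ and $U_{i+1}$ contain $S_i[z_i,M_0]$ and $S_{i+1}[z_i,M_0]$ respectively, and the claim follows. Otherwise let $x$ be the vertex of $[\ol z,\ol z_i]$ at distance $L$ from $\ol z$. By Lemma \ref{lem:thin}(1), $x$ is within $\lambda+2\delta$ of $S_i$ and $S_{i+1}$. Also $\dc(\ol z,x_0)\le 2L$, so $x_0$ has a lift within word distance $f(2L)$ of $z$. By \eqref{eq:shallow}, both $U_i$ and $U_{i+1}$ come within $c_0$ of this lift. Hence $U_i^+$ meets $U_{i+1}^+$.

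Theorem \ref{thm:thick} now shows that $U_i^+$ touches $U_{i+2}^+$ for some $i$. By Lemma \ref{lem:locality}, $S_i$ and $S_{i+2}$ are linked.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fill}]
Since $G$ is residually finite, we can choose $P_i'\le P_i\cap G_0$ so that (F5) and Lemma \ref{lem:linked} apply whenever $N_i\le P_i'$. Fix such a filling. From here on, constants may depend on it.

By (F5), a finite index subgroup $G_1\le G_0/K$ acts geometrically on a CAT(0) cube complex $Z$. Take a $G_1$-equivariant quasi-isometry $\psi\colon\ol G\to Z^{(0)}$, and let every vertex be within $a$ of its image. For a hyperplane $H$, let $Q_H\subset\ol G$ be the preimage under $\psi$ of the $a$-neighborhood of $N(H)$.

The union of all geodesics of $\Cs/K$ with endpoints in $Q_H$ is $2\delta$-quasiconvex. Let $S_H$ be its union with all the horoballs that it meets. Then $S_H$ is full. The sets $Q_H$ are uniformly quasiconvex in $\ol G$, and peripheral cosets in $\ol G$ are finite. So by (F3), $S_H\cap\ol G$ lies within a uniform distance of $Q_H$.

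Join distinct hyperplanes $H,H'$ in $\Delta$ when $S_H$ and $S_{H'}$ are linked. This graph is $G_1$-invariant, and it is square-free by Lemma \ref{lem:linked}. If $H$ crosses $H'$, then $Q_H$ meets $Q_{H'}$, so they are adjacent. If they are adjacent, then $S_H\cap\ol G$ and $S_{H'}\cap\ol G$ are within $2M_0$ of each other, so $H$ and $H'$ are a bounded distance apart.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

It remains to pass from a square-free cubulation to a Coxeter group. For this we need a finite graph.

Suppose that $G$ acts on a simplicial graph $\Delta$ and that $K$ is a normal subgroup. Let $\Delta/K$ be the simplicial graph on the $K$-orbits of vertices in which two distinct orbits are adjacent if they contain adjacent vertices. We say that $K$ \emph{respects} a set $F$ of vertices if the quotient map takes the subgraph induced on $F$ isomorphically onto an induced subgraph of $\Delta/K$.

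\begin{prop}\label{prop:finite}
Let a virtually special hyperbolic group $G$ act on a square-free graph $\Delta$, with finitely many orbits of vertices and edges and with quasiconvex vertex stabilizers. For every finite set $F$ of vertices, there is a finite index normal subgroup $G'\le G$ that respects $F$ and for which $\Delta/G'$ is square-free.
\end{prop}

Since $\Delta$ need not be locally finite, this does not follow directly from residual finiteness. We prove it in the next section. Granting it, we adapt the labeling argument of Haglund and Wise \cite{HW}.

\begin{prop}\label{prop:embed}
A hyperbolic group with a square-free cubulation is hyperbolically special.
\end{prop}

\begin{proof}
Let $(Z,\Delta)$ be a square-free cubulation of $G$. The group $G$ is virtually special \cite{Agol}, and hyperplane stabilizers are quasiconvex. Let $R$ bound the distance between the carriers of adjacent hyperplanes. Call two hyperplanes \emph{close} if their carriers are within $(R+1)\dim Z$ of each other.

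Apply Proposition \ref{prop:finite} to a finite set containing a representative of each orbit of close pairs, and put $\Gamma=\Delta/G'$. The group $W_\Gamma$ is hyperbolic. Since $G'$ is normal, close hyperplanes have equal images in $\Gamma$ only if they are equal, and adjacent images only if they are adjacent.

Label each edge of $Z$ by the generator of $W_\Gamma$ given by its hyperplane. The labels of crossing hyperplanes commute, so the product of the labels along a path depends only on its endpoints. After choosing a base vertex, we obtain a homomorphism $\rho\colon G'\to W_\Gamma$ and a $\rho$-equivariant map $Z^{(0)}\to W_\Gamma$.

We claim that this map is an isometric embedding. If not, some geodesic of $Z$ has a label that is not reduced. By Tits's solution of the word problem, a subpath crosses hyperplanes $H_0,\dots,H_m$, in this order, where $H_0$ and $H_m$ have the same label $s$ and the labels in between are adjacent to $s$ in $\Gamma$.

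Let $1\le l\le m$, and suppose that $H_1,\dots,H_{l-1}$ are adjacent to $H_0$ in $\Delta$. Let $x$ be the vertex of the path just before $H_l$. The hyperplanes separating $x$ from $N(H_0)$ are among $H_1,\dots,H_{l-1}$. They are partially ordered by separation from $N(H_0)$, and incomparable ones cross. A chain has at most $R+1$ elements, and an antichain has at most $\dim Z$. Hence there are at most $(R+1)\dim Z$ of them, and $H_l$ is close to $H_0$.

For $l<m$ it follows that $H_l$ is adjacent to $H_0$, so the induction continues. For $l=m$ it follows that $H_m=H_0$, which is impossible along a geodesic. This proves the claim.

Thus $\rho$ is a quasi-isometric embedding. It is injective on a torsion-free finite index subgroup, whose image is undistorted in $W_\Gamma$ and hence quasiconvex.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Finitely presented $C'(1/8)$ groups are hyperbolic, so part (1) follows from Propositions \ref{prop:sc} and \ref{prop:embed}. Part (2) follows from Propositions \ref{prop:fill} and \ref{prop:embed}. The last assertion is Lemma \ref{lem:overgroup}.
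\end{proof}

\section{Finite quotients of square-free graphs}

We now prove Proposition \ref{prop:finite}. We follow the height reduction strategy of Agol, Groves, and Manning \cite{AGM09}, \cite[App.\ A]{Agol}, and Lemma \ref{lem:separate} below is essentially theirs. The additional task is to show that $4$-cycles lift at every stage.

\subsection{Sets attached to the vertices}

Enlarge $F$ so that it contains a representative of every orbit of vertices and both ends of a representative of every orbit of edges. The \emph{height} $h$ of the action is the largest size of a set of vertices with infinite pointwise stabilizer, with $h=0$ if all vertex stabilizers are finite. It is finite by \cite{GMRS}. In this subsection we assume $h\ge1$.

Let $\Sigma$ be the collection of $h$-element sets of vertices with infinite pointwise stabilizer, and let $P_\sigma$ be the setwise stabilizer of $\sigma\in\Sigma$. It is quasiconvex, since a finite intersection of quasiconvex subgroups has finite index in it. By maximality of $h$, the stabilizer $G_v$ meets $P_\sigma$ in an infinite group only if $v\in\sigma$. In particular $P_\sigma\cap P_\tau$ is finite for $\sigma\ne\tau$.

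For a vertex $v$, the set $\{g\in G:g^{-1}v\in F\}$ is a finite union of $G_v$-orbits, and these sets are uniformly quasiconvex. For $v\in\sigma$, they all pass uniformly close to a geodesic joining two limit points of $P_\sigma$. Hence $\Sigma$ has finitely many orbits. Orbit representatives give an almost malnormal collection as in Section \ref{sec:fillings}, and the horoballs $Y_\sigma$ of its cusped space are indexed by $\Sigma$.

We consider only fillings to which (F5) applies and for which $N_{Y_\sigma}$ fixes $\sigma$ pointwise. Arbitrarily long such fillings exist, by residual finiteness. Define
\[
A_v=\{g\in G:g^{-1}v\in F\}\ \cup\ \bigcup_{\sigma\ni v}Y_\sigma\ \subset\ \Cs .
\]
Then $A_{gv}=gA_v$, and $1\in A_v$ for all $v\in F$. If $u$ and $v$ are adjacent, then $A_u$ meets $A_v$. Each vertex of $\Cs$ lies in only finitely many of these sets, and $G_v$ acts cocompactly on $A_v\cap G$.

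The subgroup $G_v$ is undistorted, hence relatively quasiconvex \cite{Hruska}. It meets each $P_\sigma$ in a finite index subgroup if $v\in\sigma$, and in a finite subgroup otherwise. By the description of relative quasiconvexity in terms of cusped spaces \cite[App.\ A]{MMP}, the sets $A_v$ are therefore $\nu$-quasiconvex in $\Cs$, for some $\nu$. Put $\nu'=\nu+3\delta$.

\begin{lem}\label{lem:separate}
Fix $R$. For long fillings, the following hold for every vertex $v$.
\begin{enumerate}
\item The image $\ol A_v$ is $\nu'$-quasiconvex in $\Cs/K$.
\item If $k\in K$ and $\dc(A_v,A_{kv})\le R$, then $kv=v$.
\end{enumerate}
\end{lem}

\begin{proof}
Given $a,a'\in A_v$, choose $k'\in K\cap G_v$ so that $a''=k'a'$ is as close as possible to $a$. Let $\gamma$ be a geodesic from $a$ to $a''$. We claim that its image is a $10\delta$-local geodesic.

If not, there are $x,y$ on $\gamma$, in this order, and $n\in K$ with $\dc(x,ny)<\dc(x,y)\le10\delta$. By (F2), $y$ has depth more than $\nu$ in a horoball $Y_\sigma$, and $n\in N_{Y_\sigma}$. As $\gamma$ lies within $\nu$ of $A_v$, we get $v\in\sigma$, so $n$ fixes $v$. Then $na''$ is closer to $a$ than $a''$ is, a contradiction.

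By \cite[III.H.1.13]{BH}, any geodesic from $\ol a$ to $\ol{a'}$ lies within $3\delta$ of the image of $\gamma$, and $\gamma$ has length at most $3\dc(\ol a,\ol{a'})+6\delta$. This proves (1).

For (2), take $a,a'$ with $\dc(a,ka')\le R$. Then $kk'^{-1}$ moves $a''\in A_v$ by at most $4R+6\delta$. By (F2), this element is trivial or lies in $N_{Y_\sigma}$ for some $\sigma\ni v$. Hence $kv=v$.
\end{proof}

\begin{lem}\label{lem:follow}
Fix $C$. The following hold for long fillings.
\begin{enumerate}
\item Let $\gamma$ be a lift to $\Cs$ of a geodesic of $\Cs/K$ whose endpoints are within $C$ of $\ol A_v$. If $\gamma$ starts within $C$ of $A_v$, then it ends within $C$ of $A_v$.
\item If $A_u$ and $A_v$ are within $C$ of a common vertex, then $K$ respects $\{u,v\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $C'=C+\nu'+2\delta$, and apply Lemma \ref{lem:separate} with $R=2C'+1$. By Lemma \ref{lem:thin}(1), each vertex of $\gamma$ is within $C'$ of $A_w$ for some $w\in Kv$. By Lemma \ref{lem:separate}(2), this $w$ is unique, and it is the same for consecutive vertices. So it is always $v$. The last vertex of $\gamma$ is within $C$ of some such $A_w$, which proves (1).

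For (2), let $x$ be the common vertex. If $\ol u=\ol v$, then $u=v$ by Lemma \ref{lem:separate}(2). Suppose that $\ol u$ and $\ol v$ are adjacent. Choose $u'\in Ku$ adjacent to $v$, and $y\in A_{u'}\cap A_v$. Lift a geodesic from $\ol y$ to $\ol x$, starting at $y$. It ends at $kx$ for some $k\in K$. By (1), $kx$ is within $C$ of $A_{u'}$ and $A_v$. It is also within $C$ of $A_{ku}$ and $A_{kv}$. Lemma \ref{lem:separate}(2) gives $u'=ku$ and $v=kv$, so $u$ is adjacent to $v$.
\end{proof}

\subsection{The induction on height}

\begin{lem}\label{lem:step}
Suppose $h\ge1$. For long fillings, $K$ respects $F$ and $\Delta/K$ is square-free. Moreover, the action of $\ol G$ on $\Delta/K$ has quasiconvex vertex stabilizers and height less than $h$.
\end{lem}

\begin{proof}
The sets $A_v$ with $v\in F$ all contain $1$, so $K$ respects $F$ by Lemma \ref{lem:follow}(2). The stabilizer of $\ol v$ is the image of $G_v$. It acts cocompactly on $\ol A_v\cap\ol G$, so it is quasiconvex by Lemma \ref{lem:separate}(1) and (F3).

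Let $\ol v_1,\dots,\ol v_4$ be a $4$-cycle in $\Delta/K$. The corresponding subsets of $\Cs/K$ meet consecutively. Take $p$, $q$, and $C_1$ from Lemma \ref{lem:thin}(2), noting that $C_1$ is independent of the filling. Lift a geodesic $[p,q]$ to a path from $\tilde p$ to $\tilde q$. Choose lifts $v_1,v_2,v_3$ whose sets are within $C_1$ of $\tilde p$, and a lift $v_4$ whose set is within $C_1$ of $\tilde q$. By Lemma \ref{lem:follow}(1), $A_{v_1}$ and $A_{v_3}$ are also within $C_1$ of $\tilde q$. By Lemma \ref{lem:follow}(2), $v_1,\dots,v_4$ is then a $4$-cycle in $\Delta$. It has a diagonal, and so does its image. Thus $\Delta/K$ is square-free.

Finally, suppose that $h$ distinct vertices $\ol v_1,\dots,\ol v_h$ are fixed by an infinite subgroup of $\ol G$. This subgroup contains an element $g$ of infinite order. Put $C=\nu'+2\delta$, and apply Lemma \ref{lem:thin}(1) to geodesics from $1$ to high powers of $g$. These geodesics return to depth zero at bounded intervals, because peripheral cosets in $\ol G$ are finite. We obtain $\ol x,\ol y\in\ol G$, arbitrarily far apart, that are both within $C$ of all $h$ sets.

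By Lemma \ref{lem:follow}(1), there are lifts $x,y\in G$ and $v_1,\dots,v_h$ such that $x$ and $y$ are within $C$ of every $A_{v_i}$. Let $F'$ be the finite set of vertices $u$ with $\dc(1,A_u)\le C$. The element $x^{-1}y$ carries $(y^{-1}v_i)_i$ to $(x^{-1}v_i)_i$, and both are $h$-tuples of distinct vertices of $F'$. The elements carrying one such tuple to another form a coset of a pointwise stabilizer. That stabilizer is finite or lies in some $P_\sigma$, so its image in $\ol G$ is finite. Therefore $\ol x^{-1}\ol y$ takes only finitely many values, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:finite}]
We induct on $h$. If $h=0$, then vertex stabilizers are finite and $\Delta$ is locally finite. So only finitely many elements of $G$ move a vertex of $F$ to within distance four of $F$. By residual finiteness, some finite index normal subgroup $G'$ contains none of them except the identity. It respects $F$. A $4$-cycle in $\Delta/G'$ lifts to a path of length four from a vertex $v$ to $gv$, with $g\in G'$. Translating $v$ into $F$ shows that $g=1$. The lift is thus a $4$-cycle, and it has a diagonal.

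If $h\ge1$, take a filling as in Lemma \ref{lem:step}. The group $\ol G$ is hyperbolic and virtually special by (F5). The inductive hypothesis therefore applies to its action on $\Delta/K$ and to the image of $F$. The preimage in $G$ of the resulting subgroup is the required $G'$. This completes the proof of the proposition, and with it the proof of the Main Theorem.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{Agol} I.~Agol. The virtual Haken conjecture. With an appendix by I.~Agol, D.~Groves, and J.~Manning. \emph{Doc. Math.}, 18, 2013.

\bibitem{AGM09} I.~Agol, D.~Groves, and J.~F. Manning. Residual finiteness, QCERF and fillings of hyperbolic groups. \emph{Geom. Topol.}, 13, 2009.

\bibitem{AGM16} I.~Agol, D.~Groves, and J.~F. Manning. An alternate proof of Wise's malnormal special quotient theorem. \emph{Forum Math. Pi}, 4, 2016.

\bibitem{ALR} I.~Agol, D.~D. Long, and A.~W. Reid. The Bianchi groups are separable on geometrically finite subgroups. \emph{Ann. of Math.}, 153, 2001.

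\bibitem{Bowditch} B.~H. Bowditch. Relatively hyperbolic groups. \emph{Internat. J. Algebra Comput.}, 22, 2012.

\bibitem{BH} M.~R. Bridson and A.~Haefliger. \emph{Metric spaces of non-positive curvature}. Springer, 1999.

\bibitem{DHS} F.~Dahmani, M.~Hagen, and A.~Sisto. Dehn filling Dehn twists. \emph{Proc. Roy. Soc. Edinburgh Sect. A}, 151, 2021.

\bibitem{Davis} M.~W. Davis. \emph{The geometry and topology of Coxeter groups}. Princeton University Press, 2008.

\bibitem{DFWZ} S.~Douba, B.~Fl\'echelles, T.~Weisman, and F.~Zhu. Cubulated hyperbolic groups admit Anosov representations. arXiv:2309.03695.

\bibitem{Gavril} F.~Gavril. The intersection graphs of subtrees in trees are exactly the chordal graphs. \emph{J. Combin. Theory Ser. B}, 16, 1974.

\bibitem{Genevois} A.~Genevois. Coning-off CAT(0) cube complexes. arXiv:1603.06513.

\bibitem{GMRS} R.~Gitik, M.~Mitra, E.~Rips, and M.~Sageev. Widths of subgroups. \emph{Trans. Amer. Math. Soc.}, 350, 1998.

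\bibitem{GM} D.~Groves and J.~F. Manning. Dehn filling in relatively hyperbolic groups. \emph{Israel J. Math.}, 168, 2008.

\bibitem{Hagen} M.~F. Hagen. Weak hyperbolicity of cube complexes and quasi-arboreal groups. \emph{J. Topol.}, 7, 2014.

\bibitem{Haglund} F.~Haglund. Finite index subgroups of graph products. \emph{Geom. Dedicata}, 135, 2008.

\bibitem{HW} F.~Haglund and D.~T. Wise. Special cube complexes. \emph{Geom. Funct. Anal.}, 17, 2008.

\bibitem{Hruska} G.~C. Hruska. Relative hyperbolicity and relative quasiconvexity for countable groups. \emph{Algebr. Geom. Topol.}, 10, 2010.

\bibitem{IMN} G.~Italiano, M.~Migliorini, and A.~Ng. Improved algebraic fibrations of high-dimensional hyperbolic groups. arXiv:2606.05091.

\bibitem{JNW} K.~Jankiewicz, S.~Norin, and D.~T. Wise. Virtually fibering right-angled Coxeter groups. \emph{J. Inst. Math. Jussieu}, 20, 2021.

\bibitem{JS} T.~Januszkiewicz and J.~\'Swi\k{a}tkowski. Hyperbolic Coxeter groups of large dimension. \emph{Comment. Math. Helv.}, 78, 2003.

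\bibitem{LMSSW} J.-F. Lafont, B.~Minemyer, G.~Sorcar, M.~Stover, and J.~Wells. High dimensional hyperbolic Coxeter groups that virtually fiber. arXiv:2502.12906.

\bibitem{LS} R.~C. Lyndon and P.~E. Schupp. \emph{Combinatorial group theory}. Springer, 1977.

\bibitem{MMP} J.~F. Manning and E.~Mart\'inez-Pedroza. Separation of relatively quasiconvex subgroups. \emph{Pacific J. Math.}, 244, 2010.

\bibitem{Ollivier} Y.~Ollivier. \emph{A January 2005 invitation to random groups}. Ensaios Matem\'aticos 10, 2005.

\bibitem{Osajda} D.~Osajda. A construction of hyperbolic Coxeter groups. \emph{Comment. Math. Helv.}, 88, 2013.

\bibitem{Osin} D.~V. Osin. Peripheral fillings of relatively hyperbolic groups. \emph{Invent. Math.}, 167, 2007.

\bibitem{Rips} E.~Rips. Subgroups of small cancellation groups. \emph{Bull. London Math. Soc.}, 14, 1982.

\bibitem{Scott} P.~Scott. Subgroups of surface groups are almost geometric. \emph{J. London Math. Soc.}, 17, 1978.

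\bibitem{Sisto} A.~Sisto. On metric relative hyperbolicity. arXiv:1210.8081.

\bibitem{Wise04} D.~T. Wise. Cubulating small cancellation groups. \emph{Geom. Funct. Anal.}, 14, 2004.

\bibitem{Wise21} D.~T. Wise. \emph{The structure of groups with a quasiconvex hierarchy}. Annals of Mathematics Studies 209, Princeton University Press, 2021.

\end{thebibliography}

\end{document}
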